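\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\title[A finitely presented amenable periodic group]
{Construction of an infinite finitely presented amenable periodic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the amenable case of the Burnside problem for finitely presented
groups: there is an infinite finitely presented group that is both periodic and
amenable. Finitely many local rules force an infinite hierarchy of wreath
products. Most levels of the hierarchy shorten the powers of every element,
and rare levels carry almost invariant measures.
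\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is amenability of finitely presented periodic groups. We prove the
following.

\medskip
{\bf Theorem.} {\it There is an infinite finitely presented amenable group in
which every element has finite order.}
\medskip

This statement belongs both to the Burnside problems and to Day's problem on
amenable groups. We recall the relevant part of each story.

\subsection{Burnside-type problems and amenability}

Infinite finitely generated periodic groups were first constructed by
E.~S.~Golod \cite{Golod}, and examples of bounded exponent by P.~S.~Novikov and
S.~I.~Adian \cite{NA}. M.~Day \cite{Day} asked whether every amenable group is
\emph{elementary}, that is, obtained from finite and abelian groups by
subgroups, quotients, extensions and directed unions. C.~Chou \cite{Chou} proved
two theorems on finitely generated elementary amenable groups. Such a group is
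finite if it is periodic, and it is virtually nilpotent if it has no free
subsemigroup of rank two.

An infinite finitely generated amenable periodic group is therefore never
elementary. The first examples were R.~I.~Grigorchuk's groups of intermediate
growth \cite{Gr80,Gr84}. They are far from finitely presented. Any finitely
presented group mapping onto one of them contains a nonabelian free subgroup;
see \cite{BGH} for this and many related results.

\subsection{Problems of finite presentation}

Grigorchuk \cite{Gr98} obtained a finitely presented amenable group that is not
elementary, as an ascending HNN extension of his first group. A.~Yu.~Olshanskii
and M.~V.~Sapir \cite{OS} obtained finitely presented nonamenable
periodic-by-cyclic groups. In both cases the group maps onto $\mathbb Z$.

For semigroups, I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov \cite{IK}
constructed an infinite finitely presented example with the identity $x^9=0$.
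In 2026 OpenAI constructed an infinite finitely presented periodic group
\cite{O1} and showed that it is residually finite and virtually a $2$-group
\cite{O2}. These are the results closest to ours. That group is a Steinberg
group with Kazhdan's property (T), so it is not amenable. A separate manuscript
\cite{O3} gives an infinite finitely presented simple amenable group. To our
knowledge, the following question has remained open.

\medskip
{\bf Question.} {\it Is every finitely presented amenable periodic group finite?}
\medskip

The answer is negative. Here is the precise result.

\begin{theorem}\label{main}
There are finitely presented groups $G_n$ and finite groups $Q_n$ acting
transitively on finite sets $Z_n$, for $n\ge n_0$, such that
\[
 G_n\cong G_{n+1}\wr_{Z_n}Q_n ,
\]
and the group $G=G_{n_0}$ is infinite, periodic and amenable.
\end{theorem}

\begin{corollary}
There is a finitely presented amenable group that has no free subsemigroup and
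is not virtually nilpotent. Thus both theorems of Chou fail for finitely
presented amenable groups.
\end{corollary}

The corollary follows because a finitely generated periodic virtually nilpotent
group is finite.

\section{Local rules, hierarchies and the plan of the proof}

\subsection{Origin of the method}

We take a general theme from \cite{IK}: a finite list of relations can force an
infinite hierarchy. The constructions also resemble each other in two ways.
A word is read as a path, and a long path becomes short when
viewed from a remote level. Local relations can carry information over long
distances if every path has room to move. In \cite{IK} the levels are macrotiles
and the room comes from pasted tiles. Here the levels are wreath products and
the room comes from a product of several copies of a finite space.

Other ideas are borrowed as well. The way a table of rules describes the next
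table is the fixed-point method of B.~Durand, A.~Romashchenko and A.~Shen
\cite{DRS}, which was applied to presentations of algebras in \cite{O1}. Storing
generators in the coordinates of a wreath product is a classical device, used
for instance by P.~M.~Neumann \cite{Neu}. Proving periodicity by shortening
coordinates comes from \cite{Gr80}, and varying a construction from level to
level from \cite{Gr84,Er}. Slowly varying product measures are the tool of
K.~Juschenko and N.~Monod \cite{JM}. Short presentations of alternating groups
are known \cite{GKKL}; we need one whose generators move every point a bounded
distance.

\subsection{A simplified picture}

Let $G'$ have many generators $\theta'_i$, with each relation involving at most
$c$ of them. Take a finite set $X$ with a marked point $\xi_i$ for each $i$. A
single element of $G'\wr_{X^c}Q$ can store all the generators: put $\theta'_i$ at
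every point whose $a$-th component is $\xi_i$. Do this for $a=1,\dots,c$. The $c$
stored copies meet at the points $(\xi_{i_1},\dots,\xi_{i_c})$. One relation
between the storing elements, restricted to a suitable set of such points,
imposes very many relations of $G'$ at once. So the wreath product can have a
much shorter presentation than $G'$.

\subsection{Why two geometries are needed}

If $X$ is a Hamming cube, the group acting on it has bounded exponent. This
gives periodicity, but offers no useful almost invariant measures. If $X$ is a
long segment, such measures exist, but elements may have very long cycles.
Amenability needs only a sparse sequence of good levels. We therefore use
segments rarely, and let the cubes between them undo the growth of lengths.

\subsection{Contents and conventions}

Section~\ref{rules} describes the relations we use, and Section~\ref{regs} the
two geometries. Section~\ref{enc} builds one level from the next.
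Section~\ref{close} closes the hierarchy. Periodicity is proved in
Section~\ref{per} and amenability in Section~\ref{amen}.

Groups act on the right, and $x^y=y^{-1}xy$. If $Q$ acts on a finite set $Z$, not
necessarily faithfully, then $H\wr_ZQ=H^Z\rtimes Q$. Conjugation by $q$ carries
the coordinate $z$ to $zq$. An element $g=(g_z)q$ has \emph{coordinates} $g_z$,
and $(gh)_z=g_zh_{zg}$.

Throughout, $c=13$ and $F=\SL_2(\mathbb F_5)$. The group $F$ is perfect, has order
$120$ and exponent $60$, has trivial Schur multiplier, and maps onto $\Alt(5)$.

\section{Letters, rules and tables}\label{rules}

\subsection{Rules}

A \emph{letter} in a group $H$ is a homomorphism $\theta\colon F\to H$. Letters
\emph{commute} if their images do, and then their pointwise product is a letter.
The subgroup generated by some letters is the one generated by their images.
An $r$-tuple of letters is the same as a homomorphism $W_r\to H$, where $W_r$ is
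the free product of $r$ copies of $F$.

\begin{definition}
A \emph{rule} of arity $r$ is a finitely normally generated normal subgroup $R$
of $W_r$ with $R=[R,W_r]$. A tuple of letters \emph{obeys} $R$ if the
corresponding homomorphism kills $R$.
\end{definition}

\begin{proposition}[On sources of rules]\label{sources}
{\rm(a)} If $u,v$ are letters in $W_r$, then the normal closure $R$ of the
elements $u(f)v(f)^{-1}$ is a rule. A product of finitely many rules is a rule.

{\rm(b)} If $N$ is normal of finite index in $W_r$, then $[N,W_r]$ is a rule of
finite index. It equals $N$ if $W_r/N$ has trivial Schur multiplier.
\end{proposition}

\begin{proof}
(a) Modulo $[R,W_r]$ the elements $u(f)v(f)^{-1}$ are central. Hence they form a
homomorphism from $F$ to an abelian group, which is trivial. The statement on
products is immediate.

(b) Since $W_r$ is perfect, the five-term exact sequence shows that $N/[N,W_r]$
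is a quotient of $H_2(W_r/N,\mathbb Z)$. So $[N,W_r]$ has finite index and is
finitely generated. The three subgroup lemma gives $[[N,W_r],W_r]=[N,W_r]$.
\end{proof}

By (a), each of the following is expressed by a rule: a letter is trivial;
several letters are equal; two letters commute;
$\theta_1^{\theta_2(b)}=\theta_3$ for a fixed $b\in F$.

\begin{proposition}[On splitting]\label{split}
Let $H_z$ be finitely many pairwise commuting subgroups of a group. Let
$\theta_{j,z}$ be letters in $H_z$, and put $\theta_j=\prod_z\theta_{j,z}$. If
$(\theta_1,\dots,\theta_r)$ obeys a rule $R$, then so does
$(\theta_{1,z},\dots,\theta_{r,z})$ for each $z$.
\end{proposition}

\begin{proof}
Let $\varphi_z\colon W_r\to H_z$ be given by the last tuple. For $w\in R$ we have
$\prod_z\varphi_z(w)=1$. So $\varphi_z(w)$ lies in the product of the other
subgroups and commutes with $H_z$. Hence $\varphi_z$ kills $[R,W_r]=R$.
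\end{proof}

\subsection{Letters controlled by a circuit}

For a subset $S$ of a finite set $E$, let $\delta_S$ be the letter in $F^E$ that
puts $f$ in the coordinates from $S$ and $1$ elsewhere. We shall use the
following fact.
\begin{equation}\label{diag}
\parbox{0.85\textwidth}{If the sets $S_j$ cover $E$ and separate its points,
then the letters $\delta_{S_j}$ generate $F^E$.}
\end{equation}
Indeed, consider the sets $S$ for which $\delta_S(F)$ lies in the generated
subgroup. They are closed under intersections, because $F$ is perfect, and
therefore under differences. So they include all singletons.

Let $E$ be a set of nonzero vectors in $\{0,1\}^r$ and $S_j=\{e\in E:e_j=1\}$. By
\eqref{diag}, the letters $\delta_{S_j}$ define an epimorphism $W_r\to F^E$. The
group $F^E$ has trivial multiplier, so the kernel is a rule. We call it the
\emph{Boolean rule} of $E$. It is \emph{full} if $E$ contains all nonzero vectors.

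\begin{proposition}[On Boolean decomposition]\label{bool}
Let $(\theta_g)_{g\in\mathcal B}$ be a finite family of letters, any three of
which obey the full Boolean rule, repetitions being allowed. Then there are
pairwise commuting letters $\theta_e$, indexed by the nonzero
$e\in\{0,1\}^{\mathcal B}$, such that $\theta_g=\prod_{e(g)=1}\theta_e$.
\end{proposition}

\begin{proof}
We use induction on $|\mathcal B|$, the case of one letter being trivial. Fix
$g_0\in\mathcal B$. For $g\ne g_0$, the pair $(\theta_{g_0},\theta_g)$ defines a
homomorphism from $F^3$. Write $\theta_g=\theta'_g\theta''_g$, where $\theta'_g$
and $\theta''_g$ are its factors for the vectors $(1,1)$ and $(0,1)$. Let $H'$ be
generated by all $\theta'_g$ and $H''$ by all $\theta''_g$.

The rule for the triples $(\theta_{g_0},\theta_g,\theta_h)$ shows that $H''$
commutes with $H'$ and with $\theta_{g_0}$. It also shows that $\theta_{g_0}(f)$
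conjugates $\theta'_g(x)$ to $\theta'_g(x^f)$. By Proposition~\ref{split}, both
families $(\theta'_g)$ and $(\theta''_g)$ satisfy the hypothesis. Induction
decomposes them into letters $\theta'_e$ and $\theta''_e$, which lie in $H'$ and
$H''$ by \eqref{diag}.

Put $\delta=\prod_e\theta'_e$. Then $\delta(f)$ and $\theta_{g_0}(f)$ act on $H'$
in the same way. So $\omega(f)=\theta_{g_0}(f)\delta(f)^{-1}$ centralizes $H'$,
which contains $\delta(F)$. It follows that $\omega$ is a letter commuting with
$H'$ and $H''$. The required letters are the $\theta'_e$, the $\theta''_e$ and
$\omega$.
\end{proof}

Consider a Boolean circuit on the cube $\{0,1\}^K$. Each of its gates is either
an input or a Boolean function of two earlier gates. We identify a gate with the
subset of the cube where it equals $1$. A \emph{half-cube} is a set on which one
input has a prescribed value.

\begin{definition}
Let $V$ be a gate. Letters $\theta_g$, one for each gate $g$, form a
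\emph{$V$-family} if the following rules hold.
\begin{itemize}
\item[(B1)] Any three of them obey the full Boolean rule.
\item[(B2)] Each pair $(\theta_V,\theta_g)$ obeys the Boolean rule of
$\{(1,0),(1,1)\}$.
\item[(B3)] If $g=\phi(g_1,g_2)$, then
$(\theta_V,\theta_g,\theta_{g_1},\theta_{g_2})$ obeys the Boolean rule of
$\{(1,\phi(e_1,e_2),e_1,e_2):e_1,e_2\in\{0,1\}\}$.
\end{itemize}
\end{definition}

\begin{proposition}[On components]\label{comp}
Letters $\theta_g$ form a $V$-family if and only if there are pairwise commuting
letters $\theta_z$, $z\in V$, with $\theta_g=\prod_{z\in g\cap V}\theta_z$. These
\emph{components} are uniquely determined and lie in the subgroup generated by
the $\theta_g$.
\end{proposition}

\begin{proof}
Products of this form satisfy the rules, since the rules hold in each component.
Conversely, take the letters $\theta_e$ of Proposition~\ref{bool}. Suppose that a
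rule in (B2) or (B3) omits a nonzero vector $\eta$. It then says that the product
of the $\theta_e$, over all $e$ restricting to $\eta$, is trivial. Each factor of
a trivial product of commuting letters has abelian image, and so is trivial.

Thus $\theta_e\ne1$ is possible only when $e(V)=1$ and $e$ is the evaluation of
the circuit at some point $z$. This point lies in $V$, and we put
$\theta_z=\theta_e$. The last assertion follows from \eqref{diag}.
\end{proof}

Write $\theta[U]=\prod_{z\in U\cap V}\theta_z$. When this notation occurs in a
defining relation, the circuit will have a designated gate $g$ computing $U$, and
$\theta[U]$ stands for $\theta_g$. By \eqref{diag},
\begin{equation}\label{half}
\parbox{0.85\textwidth}{the letters $\theta[U\cap C]$, where $C$ runs over the
half-cubes, generate the same subgroup as the components $\theta_z$,
$z\in U\cap V$.}
\end{equation}

\subsection{Tables}

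A \emph{table} on a finite set $I$ of \emph{names} is a finite set of entries
$(R;i_1,\dots,i_r)$, where $R$ is a rule of arity $r\le c$ and $i_j\in I$. The
\emph{group of the table} is generated by letters $\theta_i$, $i\in I$, subject
to the relations that $(\theta_{i_1},\dots,\theta_{i_r})$ obeys $R$ for each
entry. This group is finitely presented. A subgroup generated by at most $c$ of
the letters $\theta_i$ is called \emph{local}.

We need rules that keep local subgroups finite. Put $B=120^{c^2}$ and $P_0=1$.
For $r=1,\dots,c$, let $N_r$ be the intersection of the kernels of all
homomorphisms from $W_r$ to the finite group $P_{r-1}\wr\Sym(B)$. Put
\[
 \Lambda_r=[N_r,W_r],\qquad P_r=W_r/\Lambda_r .
\]
By Proposition~\ref{sources}, $\Lambda_r$ is a rule and $P_r$ is finite.

\begin{definition}
A table is \emph{standard} if $0$ is a name and the entries say that
$\theta_0=1$, that every $r$-tuple of letters obeys $\Lambda_r$ for $r\le c$, and
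that each $c$-tuple $(\theta_i,\dots,\theta_i)$ obeys the rule ``all letters are
equal''.
\end{definition}

The last entries are redundant as relations, but they will be needed in the
encoding. In the group of a standard table all local subgroups are finite.

Fix an epimorphism $F\to\Alt(\{0,\dots,4\})$. Let $\pi_x$ be its translate acting
on the \emph{block} $\{x,\dots,x+4\}$. Let $N$ be the kernel of the homomorphism
$W_{13}\to\Alt(17)$ given by $\pi_0,\dots,\pi_{12}$, and put $\Omega=[N,W_{13}]$.

All our tables use one fixed finite list $\mathcal L$ of rules. It consists of
$\Lambda_1,\dots,\Lambda_c$, the rule $\Omega$, the Boolean rules of arity at
most $4$, and the rules of arity at most $c$ listed after
Proposition~\ref{sources}.

\section{Geometric structure of the registers}\label{regs}

The names of level $n$ form the set $I_n=\{0,\dots,2^n-1\}$. From now on $n$ is
large.

\begin{definition}
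A \emph{register} for level $n$ consists of a table with letters $\tau_t$, a
transitive action of its group $A$ on a finite set $X$, and distinct
\emph{codewords} $\xi_i\in X$, $i\in I_{n+1}$. The elements $\tau_t(b)$, $b\in F$,
are called \emph{moves}. We require the following.
\begin{itemize}
\item[(A1)] The group $A$ is finite, and the kernel of its action is central.
\item[(A2)] The stabilizer of each codeword is generated by the moves fixing it.
\item[(A3)] Each orbit of a local subgroup has at most $120^c$ points and
contains at most one codeword.
\end{itemize}
\end{definition}

We construct two sequences of registers. Both are \emph{explicit} in the
following sense. The set $X$ is coded by binary strings of one length. In time
polynomial in $n$ one can write down the table, test membership in $X$, apply a
move to a point, and recognize a codeword together with its name. This will be
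evident from the definitions.

\subsection{The cubical register}

Put $m=120c+1$ and $A=F^{m(n+1)}$. The letters are the direct factors, and the
table says that distinct letters commute. The group acts on $X=A$ by right
multiplication. Write $i\in I_{n+1}$ with $n+1$ binary digits, represent the two
digits by two fixed elements of $F$, and repeat the resulting string $m$ times.
This is $\xi_i$.

Distinct codewords differ in at least $m$ positions, and a move changes at most
one position. Stabilizers are trivial. So (A1)--(A3) hold.

\subsection{The linear register}

Put
\[
 k=n^3,\qquad X=\{0,\dots,2^k+3\},\qquad w=2^{k-n-3},\qquad \xi_i=4wi .
\]
The blocks contained in $X$ are indexed by $0\le x<2^k$, that is, by the cube
$\{0,1\}^k$. Put $M=128$. Take an explicit circuit on this cube, of size
polynomial in $n$, with gates for the following sets:
\begin{itemize}
\item $V_u=\{x:x\equiv u\bmod M\}$, for $u\in\mathbb Z/M$;
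\item $Y_j=\{x:j\le x<2^k-12+j\}$, for $0\le j\le12$;
\item all half-cubes $C$ and all intersections $E_{d,\beta,\varepsilon}\cap C$.
\end{itemize}
Here $E_{d,\beta,\varepsilon}$ is the set of $x$ for which the binary digit of
$x+d$ in position $\beta$ equals $\varepsilon$, where $0\le d\le4$ and
$0\le\beta\le k$.

The letters are $\tau_{u,g}$, where $u\in\mathbb Z/M$ and $g$ is a gate. The table
says the following.
\begin{itemize}
\item[(T1)] For each $u$, the letters $\tau_{u,g}$ form a $V_u$-family.
\item[(T2)] Let $u\ne u'$. If $u+d\equiv u'+d'$ for some $0\le d,d'\le4$, fix such
a pair. Then $\tau_u[E_{d,\beta,\varepsilon}\cap C]$ commutes with
$\tau_{u'}[E_{d',\beta,1-\varepsilon}\cap C']$ for all $\beta,\varepsilon,C,C'$.
If there is no such pair, then $\tau_u[C]$ commutes with $\tau_{u'}[C']$ for all
$C,C'$.
\item[(T3)] For each $u$, the tuple
$(\tau_u[Y_0],\tau_{u+1}[Y_1],\dots,\tau_{u+12}[Y_{12}])$ obeys $\Omega$.
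\end{itemize}
Let $\tau_{u,g}$ act on $X$ as $\prod_{x\in g\cap V_u}\pi_x$.

We use two published facts. First, $\Alt(L)$ has a presentation on the
$3$-cycles $y_j=(j,j+1,j+2)$ in which each relator is either a commutator
$[y_i,y_j]$ with $|i-j|>2$ or a word in three consecutive generators
(A.~M.~Vershik and M.~A.~Vsemirnov \cite{VV}). Second, for $L\ge8$ a perfect
central extension of $\Alt(L)$ is either $\Alt(L)$ or its double cover, and in
the double cover a product of two disjoint transpositions lifts to elements of
order $4$ (I.~Schur \cite{Schur}).

\begin{proposition}[On the linear register]\label{lin}
These data form a register. The group $A$ acts as $\Alt(X)$, and every move
displaces every point by at most $4$.
\end{proposition}

\begin{proof}
{\it The action.} Blocks with the same residue are disjoint, so (T1) holds for
the permutations. In the first case of (T2), blocks $x\in V_u$ and $x'\in V_{u'}$
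meet if and only if $x+d=x'+d'$. In the second case they never meet. Hence the
permutations named in (T2) have disjoint supports.

The tuple in (T3) is a product, over $x\in V_u\cap Y_0$, of the tuples
$(\pi_x,\dots,\pi_{x+12})$. These have disjoint supports, so (T3) holds. Thus $A$
acts on $X$. Its image is $\Alt(X)$, and the bound on displacements is clear.

{\it Relations between components.} By (T1), $A$ is generated by components
$\theta_x$, $0\le x<2^k$, and $\theta_x$ acts as $\pi_x$. Consider two disjoint
blocks $x,x'$. If their residues agree, then $\theta_x$ and $\theta_{x'}$ commute
by (T1). Otherwise they commute by (T2) and \eqref{half}; in the first case of
(T2) we use that $x+d$ and $x'+d'$ differ in some digit. Proposition~\ref{split}
now applies to (T3). It shows that any $13$ consecutive components obey $\Omega$.

{\it Condition {\rm(A1)}.} Let $h$ be an element that lies in the subgroup
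generated by five consecutive components and acts trivially on $X$. All blocks
meeting these five are among some $13$ consecutive blocks. So $h$ commutes with
their components by the rule $\Omega$. It also commutes with all other components.
Hence such elements generate a central subgroup $N^*$ that acts trivially.

In $A/N^*$, five consecutive components satisfy every relation that they satisfy
in $\Alt(X)$. Therefore each $y_j$ has one and the same lift in all components
whose blocks contain its support. These lifts generate $A/N^*$. Three consecutive
cycles $y_j$ lie in one block. Two disjoint cycles lie in blocks that are either
disjoint or among five consecutive ones. So the lifts satisfy the relations of
\cite{VV}, and $A/N^*=\Alt(X)$. The group $A$ is perfect, and (A1) follows.

{\it Condition {\rm(A2)}.} Let $\xi\in X$, and let $A'$ be generated by the moves
fixing $\xi$. Suppose that the block $x\in V_u$ does not contain $\xi$. At most
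one block with residue $u$ contains $\xi$. Choose a half-cube $U$ containing $x$
and not that block. The letters $\tau_u[U\cap C]$ fix $\xi$, so
$\theta_x(F)\le A'$ by \eqref{half}.

Next suppose that the block $x\in V_u$ contains $\xi$ and that $\pi_x(b)$ fixes
$\xi$. The move $\tau_u[V_u](b)$ fixes $\xi$. It is the product of $\theta_x(b)$
and elements already known to lie in $A'$. So $\theta_x(b)\in A'$.

Any three consecutive points of $X\setminus\{\xi\}$ lie in a block. Hence $A'$
maps onto $\Alt(X\setminus\{\xi\})$. By Schur's theorem it contains the kernel of
the action. Thus $A'$ is the whole stabilizer.

{\it Condition {\rm(A3)}.} The blocks used by $c$ letters cover at most $5c<M$
residue classes. So each orbit lies in an interval of fewer than $M$ points.
\end{proof}

\section{Encoding of the next level}\label{enc}

Fix a register for level $n$ and a standard table on $I_{n+1}$. Let $G'$ be the
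group of this table and $\theta'_i$ its letters. Put
\[
 Q=A^c,\qquad Z=X^c .
\]
We regard $Z$ as a subset of a cube by concatenating codes. A move of $Q$ is a
move in one of its $c$ factors.

\subsection{Control sets}

Let $V_a$ be the set of $z\in Z$ for which $z_a$ is a codeword. For a move $s$ of
$Q$ put
\[
 V_{a,s}=\{z\in V_a:(zs)_a=z_a\}.
\]
This set is invariant under $s$. For a rule $R\in\mathcal L$ of arity $r$, let
$U_R$ be the set of $z\in Z$ such that $z_1=\xi_{i_1},\dots,z_r=\xi_{i_r}$ for some
entry $(R;i_1,\dots,i_r)$ of the table of $G'$.

The \emph{control sets} are
\[
 V_a,\qquad C\cap C',\qquad V_{a,s}\cap C,\qquad (V_{a,s}\cap C)s,\qquad U_R ,
\]
where $C$ and $C'$ run over the half-cubes. Fix a circuit with a designated gate
for each control set.

\subsection{Defining relations}

The new table has three kinds of letters. The \emph{moving letters} are
$\tau_{a,t}$, where $1\le a\le c$ and $t$ is a name of the register. The
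\emph{lamps} are $D_{a,g}$, where $1\le a\le c$ and $g$ is a gate. Finally, there
are \emph{unused} letters, among them the one with name $0$. The entries are as
follows.
\begin{itemize}
\item[(R0)] The entries of a standard table. All unused letters are trivial.
\item[(R1)] For each $a$, the letters $\tau_{a,t}$ satisfy the table of the
register. Moving letters with different $a$ commute.
\item[(R2)] For each $a$, the lamps $D_{a,g}$ form a $V_a$-family.
\item[(R3)] $D_a[V_{a,s}\cap C]^s=D_a[(V_{a,s}\cap C)s]$ for all $a$, all moves
$s$ and all half-cubes $C$.
\item[(R4)] $D_a[C_0\cap C]$ commutes with $D_{a'}[C_1\cap C']$ for all
$a,a',C,C'$ and all complementary half-cubes $C_0,C_1$.
\item[(R5)] $(D_1[U_R],\dots,D_r[U_R])$ obeys $R$, for each $R\in\mathcal L$ of
arity $r$.
\end{itemize}
Let $H$ be the group of this table.

\begin{proposition}[On encoding]\label{encode}
There is an isomorphism $\psi\colon H\to G'\wr_ZQ$ with the following values. It
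sends $\tau_{a,t}$ to $\tau_t$ in the $a$-th factor of $Q$. It sends $D_{a,g}(f)$
to the element of $(G')^Z$ whose coordinate at $z$ is $\theta'_i(f)$ if $z\in g$
and $z_a=\xi_i$, and is $1$ if $z\notin g\cap V_a$.
\end{proposition}

\begin{proof}
{\bf 1. The homomorphism $\psi$ exists.} We send unused letters to the trivial
letter. Relations (R1)--(R4) hold by inspection of coordinates. The tuple in (R5)
obeys $R$ at the points of $U_R$ by the table of $G'$, and it is trivial
elsewhere. It remains to check that any $r\le c$ of the images obey $\Lambda_r$.

If none of the $r$ letters is moving, then their coordinates at each point form
an $r$-tuple of letters $\theta'_i$, possibly including $\theta'_0=1$. Such a
tuple obeys $\Lambda_r$.

Suppose that some of them are moving, and let $O\subset Z$ be an orbit of the
group generated by these. By (A3), $|O|\le B$, and at most one codeword occurs in
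each component of $O$. So the coordinates of each lamp on $O$ are either trivial
or equal to a single letter $\theta'_i$. There are at most $r-1$ lamps, and any
$r-1$ letters $\theta'_i$ define a homomorphism $P_{r-1}\to G'$. Hence the
homomorphism $W_r\to G'\wr\Sym(O)$ given by our tuple factors through
$P_{r-1}\wr\Sym(O)$, and it kills $N_r$.

This holds for every orbit, so $N_r$ has trivial image in $G'\wr\Sym(Z)$. By
(A1), its image in $G'\wr_ZQ$ is central. Thus $\Lambda_r=[N_r,W_r]$ is killed.

\smallskip
{\bf 2. Components of the lamps.} By (R1) there is a homomorphism $Q\to H$. We use
it to conjugate by elements of $Q$. By (R2) we have components $D_{a,z}$,
$z\in V_a$. Distinct points lie in complementary half-cubes, so (R4) and
\eqref{half} give
\begin{equation}\label{commute}
 D_{a,z}\text{ commutes with }D_{a',z'}\quad\text{whenever }z\ne z'.
\end{equation}

Relation (R3) says that two homomorphisms $F^{V_{a,s}}\to H$ agree on the letters
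$\delta_{V_{a,s}\cap C}$. These letters generate, so $D_{a,z}^s=D_{a,zs}$ for
$z\in V_{a,s}$. By (A2), an element of $Q$ fixing the codeword $z_a$ in the $a$-th
component is a product of moves with the same property. Therefore
\begin{equation}\label{transport}
 D_{a,z}^q=D_{a,zq}\quad\text{if } z\in V_a,\ q\in Q,\ (zq)_a=z_a .
\end{equation}

Finally, \eqref{commute} lets us apply Proposition~\ref{split} to (R5). We get
\begin{equation}\label{localrule}
 (D_{1,z},\dots,D_{r,z})\text{ obeys }R\quad\text{for all }z\in U_R .
\end{equation}

\smallskip
{\bf 3. A copy of $G'$ at each point.} Let $z\in Z$, $i\in I_{n+1}$ and
$1\le a\le c$. Choose $y\in Z$ and $q\in Q$ with $y_a=\xi_i$ and $yq=z$, and put
\[
 \sigma^a_{z,i}=D_{a,y}^{\,q}.
\]
By \eqref{transport} this does not depend on the choice. Consequently
$(\sigma^a_{z,i})^q=\sigma^a_{zq,i}$ for all $q\in Q$.

At $z=(\xi_i,\dots,\xi_i)$, apply \eqref{localrule} to the rule ``all letters are
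equal''. It shows that $\sigma^a_{z,i}$ does not depend on $a$. By conjugation
the same is true at every point, and we write $\sigma_{z,i}$.

Let $(R;i_1,\dots,i_r)$ be an entry of the table of $G'$. At a point $z$ with
$z_a=\xi_{i_a}$ for $a\le r$, we have $\sigma_{z,i_a}=D_{a,z}$. So
$(\sigma_{z,i_1},\dots,\sigma_{z,i_r})$ obeys $R$ by \eqref{localrule}. By
conjugation this holds at every point. Thus $\theta'_i\mapsto\sigma_{z,i}$ defines
a homomorphism $\sigma_z\colon G'\to H$.

Let $z\ne z'$ and $i,j\in I_{n+1}$. The first two factors of $Q$ act
independently and transitively. So there is $q\in Q$ with $(zq)_1=\xi_i$ and
$(z'q)_2=\xi_j$. Conjugation by $q$ takes $\sigma_{z,i}$ and $\sigma_{z',j}$ to
$D_{1,zq}$ and $D_{2,z'q}$, which commute by \eqref{commute}. Hence the images of
$\sigma_z$ and $\sigma_{z'}$ commute.

\smallskip
{\bf 4. The inverse map.} The maps $\sigma_z$ and $Q\to H$ combine into a
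homomorphism $\rho\colon G'\wr_ZQ\to H$. The composite $\rho\circ\psi$ fixes the
moving and unused letters. It sends $D_{a,g}$ to
$\prod_{z\in g\cap V_a}D_{a,z}=D_{a,g}$. So $\psi$ is injective.

By uniqueness of components, if $z_a=\xi_i$ then $\psi\circ D_{a,z}$ is the letter
$\theta'_i$ placed at $z$. The image of $\psi$ also contains the transitive group
$Q$. So $\psi$ is surjective.
\end{proof}

\section{Counting the letters. Closing the hierarchy}\label{close}

Call the level $n$ \emph{linear} if $n=2^{4^j}$ for some $j$, and \emph{cubical}
otherwise. At each level we use the register of the corresponding kind, and we
write $Q_n,Z_n$ for $Q,Z$. The linear level following a linear level $n$ is $n^4$.

Proposition~\ref{encode} builds level $n$ from level $n+1$, and there is no last
level from which to start. The following argument, in the manner of \cite{DRS},
defines all levels at once.

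\begin{proposition}[On the hierarchy]\label{hier}
There are $n_0$ and standard tables on $I_n$, $n\ge n_0$, such that each of them
is obtained from the next by the construction of Section~\ref{enc}.
\end{proposition}

\begin{proof}
The codes of points of $Z_n$ have length polynomial in $n$. The control sets of
level $n$ are also polynomial in number. Their list of labels depends only on the
register, and we order it in a fixed explicit way.

Let $e$ be the code of any one-tape Turing machine. Put
$S=2^{\lfloor n/3\rfloor}$. Consider the usual circuit that simulates $S$ steps of
this machine on the input $(e,n,z)$. Here $e$ and the unary number $n$ are
constants, and $z$ is variable. The circuit repeats one subcircuit, depending
only on $e$, over an $S\times S$ grid. So for fixed $e$ it has $O(S^2)$ gates, and
the type and predecessors of a gate can be computed from its number in time
polynomial in $n$.

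We \emph{designate} for the $p$-th control set the gate saying that cell $p$
contains $1$ after the last step. For the moment we do not ask what this gate
computes. With these designations, (R0)--(R5) define a table $\mathcal T_n(e)$.
It needs $O(4^{n/3})$ names, so for large $n$ we can number them consecutively by
nonzero elements of $I_n$. The other names are unused. Note that writing down
$\mathcal T_n(e)$ requires neither the next table nor a run of the machine.

For fixed $e$, membership of an entry in $\mathcal T_n(e)$ is decidable in time
polynomial in $n$. Indeed, (R1), (R3), (R4) and (R5) are explicit lists of
polynomial length. The entries of (R0), (B1) and (B2) are recognized from the
names. Those of (B3) are recognized from the local structure of the circuit.

Now consider the following algorithm. On input $(e,n,z)$, it computes which
control sets of level $n$ contain $z$, taking $\mathcal T_{n+1}(e)$ as the next
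table. It writes the answers in order at the start of the tape and stops. If $n$
is too small for these objects to be defined, it stops at once. For fixed $e$ its
running time is polynomial in $n$, by the preceding paragraph and the
explicitness of the registers.

Let $e$ be the code of a machine performing this algorithm. For large $n$, the
machine stops on $(e,n,z)$ in fewer than $S$ steps. So the designated gates do
compute the control sets defined by $\mathcal T_{n+1}(e)$. The tables
$\mathcal T_n(e)$ are the required ones.
\end{proof}

Let $G_n$ be the group of the $n$-th table, and put $G=G_{n_0}$. These groups are
finitely presented, and their local subgroups are finite. By
Proposition~\ref{encode} we may identify
\begin{equation}\label{tower}
 G_n=G_{n+1}\wr_{Z_n}Q_n .
\end{equation}
The group $G$ contains every $Q_n$, so it is infinite.

\section{Shortening of paths. Periodicity}\label{per}

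For $g\in G_n$, let $|g|\ge1$ be the least number of factors in an expression of
$g$ as a product of elements of local subgroups.

A word in the letters moves a point $z\in Z_n$ along a path. Its coordinate at $z$
is the product of the coordinates of the lamps met along the way. This gives the
following principle.
\begin{equation}\label{window}
\parbox{0.85\textwidth}{If each of the $c$ components of the path meets at most
one codeword, then the coordinate at $z$ lies in a local subgroup of $G_{n+1}$.}
\end{equation}

Let $o_z$ be the length of the orbit of $z$ under $g$. The \emph{return element}
of $g$ at $z$ is $r_z=(g^{o_z})_z\in G_{n+1}$.

\begin{proposition}[On return elements]\label{ret}
If all return elements of $g\in G_n$ have finite order, then so does $g$. At every
level, $|r_z|\le|Z_n|\,|g|$. At a cubical level, $|r_z|\le\lceil|g|/2\rceil$.
\end{proposition}

\begin{proof}
Let $o$ be the order of the image of $g$ in $Q_n$. Then $g^o$ lies in the base
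group and has coordinates $r_z^{o/o_z}$. This proves the first claim.

By (A3) and \eqref{window}, each coordinate of an element of length $1$ has
length $1$. Since $o_z\le|Z_n|$, the second claim follows.

At a cubical level $Q_n$ has exponent $60$. So $g^{o_z}$ is a product of at most
$60|g|$ elements of local subgroups. Divide them into consecutive groups of at
most $120$. Each group involves at most $120c<m$ moving letters, so its path
changes fewer than $m$ positions. Distinct codewords differ in at least $m$
positions, and \eqref{window} applies to each group. There are at most
$\lceil|g|/2\rceil$ groups.
\end{proof}

\begin{proposition}[On periodicity]\label{periodic}
Every element of $G$ has finite order.
\end{proposition}

\begin{proof}
Let $g\in G$. Take its return elements, then their return elements, and so on.
Let $\lambda_n$ be the maximum of $\lceil\log_2|h|\rceil$ over the elements
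$h\in G_n$ obtained in this way.

As long as $\lambda_n>0$, a cubical level decreases it by at least $1$. A linear
level $n$ increases it by at most $c(n^3+1)$, and is followed by $n^4-n-1$ cubical
levels. For large $n$ the decrease exceeds the increase. So $\lambda_n=0$ for some
$n$. All elements obtained at that level lie in local subgroups and have finite
order. By Proposition~\ref{ret}, $g$ has finite order.
\end{proof}

\section{Almost invariant measures. End of the proof}\label{amen}

We write $\|\cdot\|_1$ for the $\ell^1$-norm of a measure and $\mu s$ for its right
translate. By Reiter's criterion, a group with a finite generating set is amenable
if, for every $\varepsilon>0$, it carries a probability measure $\mu$ with
$\|\mu s-\mu\|_1\le\varepsilon$ for all generators $s$.

\begin{proposition}[On measures on the linear register]\label{measure}
Consider the linear register for level $n$, and put
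\[
 \varepsilon_n=\frac{4\pi\sqrt{|X|}}{w}=O\bigl(2^{\,n-n^3/2}\bigr).
\]
There is a probability measure $\nu$ on $A$ with $\|\nu s-\nu\|_1\le\varepsilon_n$
for every move $s$, such that $|xq-x|<2w$ for all $x\in X$ and all $q$ in the
support of $\nu$.
\end{proposition}

\begin{proof}
Let $e_0,e_1,\dots$ be an orthonormal basis. For $y=(j+t)w\in X$, where $j$ is an
integer and $0\le t<1$, put
\[
 v_y=\cos(\pi t/2)\,e_j+\sin(\pi t/2)\,e_{j+1}.
\]
These unit vectors satisfy $\|v_y-v_{y'}\|\le\pi|y-y'|/(2w)$. Colour the points of
$X$ independently, giving $y$ the colour $j$ with probability
$\langle v_y,e_j\rangle^2$. For a colouring $\kappa$, put
\[
 A_\kappa=\{q\in A:\ x\mapsto\kappa(xq)\text{ is nondecreasing}\}.
\]
Some permutation sorts the colours, and it can be chosen even because some colour
is repeated. So $A_\kappa$ is nonempty. To define $\nu$, choose $\kappa$ at random
and then choose a uniform element of $A_\kappa$.

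{\it The support.} Let $q\in A_\kappa$ and $\kappa(xq)=j$. Every point below
$(j-1)w$ has a smaller colour, and every point from $(j+1)w$ on has a larger one.
Hence $xq$ lies in $[(j-1)w,(j+1)w)$. So does $x$, which is the rank of $xq$ in the
sorted order. Thus $|xq-x|<2w$.

{\it Almost invariance.} We have $A_\kappa s=A_{\kappa'}$, where
$\kappa'(y)=\kappa(ys^{-1})$. So $\|\nu s-\nu\|_1$ is at most the
$\ell^1$-distance between the distributions of $\kappa$ and $\kappa'$. These
distributions are the coordinatewise squares of the unit vectors
$v=\bigotimes_yv_y$ and $v'=\bigotimes_yv_{ys^{-1}}$. All inner products
$\langle v_y,v_{y'}\rangle$ lie in $[0,1]$, and $s$ moves points by at most $4$.
Therefore
\[
 \|v-v'\|^2=2-2\prod_y\langle v_y,v_{ys^{-1}}\rangle
 \le\sum_y\|v_y-v_{ys^{-1}}\|^2\le|X|\Bigl(\frac{2\pi}{w}\Bigr)^2 .
\]
By the Cauchy--Schwarz inequality, the distance between the distributions is at
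most $2\|v-v'\|\le\varepsilon_n$.
\end{proof}

\begin{proposition}[On measures at a linear level]\label{level}
If the level $n$ is linear, then $G_n$ carries a probability measure $\mu$ with
$\|\mu s-\mu\|_1\le\varepsilon_n$ for all its generators $s=\theta_i(f)$.
\end{proposition}

\begin{proof}
Codewords are at least $4w$ apart. So each $x\in X$ has at most one codeword at
distance less than $2w$. Let $i(x)$ be its name, and put $i(x)=0$ if there is none.
For $z\in Z_n$, let $L_z$ be the local subgroup of $G_{n+1}$ generated by the
letters with names $i(z_1),\dots,i(z_c)$. Then $L=\prod_zL_z$ is a finite subgroup
of the base group in \eqref{tower}.

Let $\mu$ be the distribution of $pq$, where $p$ is uniform in $L$ and $q\in A^c$
is independent of $p$ with distribution $\nu^{\otimes c}$. For a move $s$, the
required inequality follows from Proposition~\ref{measure}.

Let $s=D_{a,g}(f)$. Then $pqs=p\,(qsq^{-1})\,q$, and the coordinate of $qsq^{-1}$
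at $z$ is $s_{zq}$. This coordinate is trivial unless $(zq)_a$ is a codeword. In
that case the codeword has name $i(z_a)$, since $|(zq)_a-z_a|<2w$. So
$qsq^{-1}\in L$ for every $q$ in the support, and $\mu s=\mu$.
\end{proof}

\begin{proposition}[On amenability]\label{amenable}
The group $G$ is amenable.
\end{proposition}

\begin{proof}
Let $n$ be a large linear level. Iterating \eqref{tower} gives
$G=G_n\wr_{Y}\overline Q$, where $Y=Z_{n_0}\times\dots\times Z_{n-1}$ and
$\overline Q$ is finite. By Proposition~\ref{encode} and induction, every
coordinate of a generator $\theta_i(f)$ of $G$ is trivial or is a generator of
$G_n$.

Take $\mu$ from Proposition~\ref{level}. Let $\overline\mu$ be the distribution of
$(h_y)q$, where the $h_y$ have distribution $\mu$, the element $q$ is uniform in
$\overline Q$, and all are independent. Right multiplication by a generator $s$
translates $q$ and replaces $h_y$ by $h_ys_{yq}$. Conditioning on $q$, we get
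\[
 \|\overline\mu s-\overline\mu\|_1\le|Y|\,\varepsilon_n .
\]

A cubical level $j$ has $\log_2|Z_j|=O(j)$. A linear level $j<n$ has
$j\le n^{1/4}$ and $\log_2|Z_j|=O(j^3)$. Hence $\log_2|Y|=O(n^2)$, and
\[
 |Y|\,\varepsilon_n\le2^{\,O(n^2)-n^3/2}\longrightarrow0 .
\]
Reiter's criterion applies.
\end{proof}

We can now finish the proof of the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
The groups $G_n$ of Section~\ref{close} are finitely presented and satisfy
\eqref{tower}, and $G=G_{n_0}$ is infinite. It is periodic by
Proposition~\ref{periodic} and amenable by Proposition~\ref{amenable}.
\end{proof}

\section{Further questions}

The group $G$ has arbitrarily large finite quotients, but we have not shown that
they separate its elements.

\medskip
{\bf Question 1.} {\it Is there an infinite finitely presented amenable periodic
group that is residually finite?}
\medskip

Our rules use perfect finite groups, and the linear levels use large alternating
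groups. So every prime occurs as the order of an element of $G$.

\medskip
{\bf Question 2.} {\it Is there an infinite finitely presented amenable $p$-group?}
\medskip

Finally, our measures give no upper bound on the size of balls. We do not
determine the growth of $G$, and the paper does not decide whether a finitely
presented group can have intermediate growth.

\end{document}
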